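\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\proof}{\noindent{\it Proof.}\enspace}
\newcommand{\qed}{\nobreak\hfill$\blacksquare$\goodbreak\medskip}
\newcommand{\sep}{\begin{center}------ O ------\end{center}}
\newcommand{\dfn}[1]{\textbf{\emph{#1}}}
\newcommand{\F}{\mathbf{F}_2}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\eps}{\epsilon}
\newcommand{\act}{\mathrm{act}}
\newcommand{\TV}{d_{\mathrm{TV}}}

\begin{document}
\title{Bernoulli Shifts of Non-Amenable Groups Contain the Bernoulli Shift of the Free Group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
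We show that the orbits of any non-trivial Bernoulli shift of any countable non-amenable group are unions of orbits of an action of $\F$ that is itself a Bernoulli shift. This identifies the actions that can serve, for all groups, in the Gaboriau--Lyons solution to von Neumann's problem. We also obtain Cartan-preserving embeddings of wreath product factors.
\end{abstract}

\bigskip\noindent
{\small\textbf{2020 Mathematics Subject Classification}: 37A20, 37A35, 20E05, 60K35}
\bigskip

A countable group that contains the free group $\F$ is non-amenable \cite{vN29}, but the converse fails \cite{Ol80}. Gaboriau and Lyons \cite{GL09} recovered the converse in measurable group theory: \emph{if $\Lambda$ is non-amenable, then the orbits of its shift on $[0,1]^\Lambda$ are unions of orbits of some free ergodic action of\/ $\F$.} Kun \cite{Ku13} gave a Lipschitz version. Bowen, Hoff and Ioana \cite{BHI18} treated Bernoulli extensions of equivalence relations, and Bowen \cite{Bo19} replaced $[0,1]$ by any non-trivial base. Some hypothesis on the action is needed, as Jiang and Wu \cite{JW26} have recently shown.

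These results do not say which action of $\F$ one gets. In \cite{GL09,BHI18,Bo19} it is extracted from a subrelation of cost greater than $1$ by Hjorth's lemma \cite{Hj06}, which does not control its isomorphism type. If $\F$ is an actual subgroup of $\Lambda$, however, the restricted action is again a Bernoulli shift. We show that this conclusion survives when there is no such subgroup.

A base $(K,\kappa)$ is a standard probability space, and it is non-trivial if $\kappa$ is not a point mass. We write $\B$ for the Bernoulli shift of $\F$ with base $[0,1]$ and Lebesgue measure.

\begin{theorem}\label{main}
Let $\Lambda$ be a countable non-amenable group and $(K,\kappa)$ a non-trivial base. There is an action of\/ $\F$ on $(K^\Lambda,\kappa^\Lambda)$ that is isomorphic to the Bernoulli shift $\B$ and is such that almost every $\Lambda$-orbit is a union of\/ $\F$-orbits.
\end{theorem}

Say that one action is \dfn{realized} in another if some isomorphism of the underlying probability spaces sends almost every orbit of the first into an orbit of the second. Since $\Lambda=\F$ is among the cases, Theorem~\ref{main} is the strongest statement of its kind:

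\begin{corollary}\label{optimal}
A probability-measure-preserving action of a countable group is realized in every non-trivial Bernoulli shift of every countable non-amenable group if and only if it is realized in $\B$. This holds for all non-trivial Bernoulli shifts of\/ $\mathbf F_r$, $2\le r<\infty$.
\end{corollary}

A free action of $\F$ inside the orbits of a factor lifts to the whole system. In contrast, Theorem~\ref{main} does not pass to extensions, even to those with spectral gap:

\begin{proposition}\label{obstruction}
If an action has finite transitive factors of unbounded cardinality, then $\B$ is not realized in it. An example is the action of $\Lambda=\mathrm{SL}_3(\Z)$ on $\mathrm{SL}_3(\Z_p)\times K^\Lambda$, which is free, ergodic and has spectral gap.
\end{proposition}

For von Neumann algebras, the theorem gives:

\begin{corollary}\label{wreath}
Let $\Lambda$ be a countable non-amenable group and $H$ a non-trivial countable abelian group. Then $L(\Z\wr\F)$ embeds in $L(H\wr\Lambda)$ as an irreducible subfactor, in such a way that the Cartan subalgebra $L(\bigoplus_{\F}\Z)$ is mapped onto $L(\bigoplus_\Lambda H)$.
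\end{corollary}

To prove Theorem~\ref{main}, we spend a small part of the entropy of the shift on a random forest of degree at most $3$. Each tree is a branching random walk in $\Lambda$ that interacts with itself, and it can be read as a process indexed by the $3$-regular tree. We split this process into a coarse part, which satisfies Dobrushin's condition, and a remainder, which is conditionally independent over finite sets. Both are then absorbed by the independent randomness lying off the tree.

Several ingredients are borrowed. The use of a Poisson process of low entropy follows \cite{Bo19}, the use of sets of small spectral radius follows \cite{BS96,PS00,Th15}, and cycles are cut as in \cite{GL09}. Revealing only part of the randomness is Moitra's marking method \cite{Mo19}. Lemma~\ref{cut} is modelled on the induction in the Lov\'asz local lemma \cite{EL75}, and Lemma~\ref{cross} on van den Berg's exchange of two samples \cite{vdB93}. Proposition~\ref{dobrushin} combines Dobrushin's comparison argument \cite{Do70} with an innovation argument in the spirit of \cite{YW71,NSZ22}. Lemma~\ref{rescale} is close to \cite{Bo11b}.

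\sep

All actions preserve a standard probability measure, null sets are neglected, and $\simeq$ denotes isomorphism of actions. Besides the mass-transport principle (see \cite{AL07}), we rely on two results.

\dfn{Seward's theorem} \cite{Se22} says that two Bernoulli shifts of a countably infinite group are isomorphic if their bases have the same Shannon entropy, finite or not.

The \dfn{Mecke formula} \cite[Ch.~4]{LP18} concerns the expected sum, over tuples of distinct points of a Poisson process, of a function of the tuple and of the remaining points. It is computed by integrating the tuple against the intensity and replacing the remaining points by an independent copy of the process.

\sep

\noindent\textbf{\large Proofs}\medskip

We begin with two ways of absorbing a process into $\B$.

\begin{lemma}\label{relative}
Let $X\to Y$ be an extension of\/ $\F$-actions and $\phi$ a Borel map on $X$. Suppose that the variables $\phi(g^{-1}x)$, $g\in\F$, are conditionally independent given $Y$ and generate together with $Y$. Then $X\times\B\simeq Y\times\B$. If the conditional law of $\phi$ has no atoms, then $X\simeq Y\times\B$.
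\end{lemma}

\proof
In the atomless case, choose, measurably in $y\in Y$, an isomorphism from the conditional law of $\phi$ to Lebesgue measure, and apply it to every translate. In general, first pair $\phi$ with a coordinate of $\B$.
\qed

The lemma applies whenever $X$ is obtained from $Y$ by sampling conditionally independent variables, each attached equivariantly to a non-empty finite subset of $\F$. Indeed, $\F$ has no torsion, so one can choose an element of each such set equivariantly.

\begin{proposition}\label{dobrushin}
Let $\F$ act freely, with finitely many orbits, on a set $I$. Let $Y$ be the action given by an invariant process $x=(x_i)_{i\in I}$ with values in a countable set, and let $\pi_i(x)$ be the conditional law of $x_i$ given the other coordinates. Suppose that, for all $x,x'$ in a set of full measure,
\[
\TV\bigl(\pi_i(x),\pi_i(x')\bigr)\le\sum_j c_{ij}\one[x_j\ne x'_j],
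\]
where $c_{ij}\ge0$ and $\sum_jc_{ij}\le1/2$ for every $i$. Then $Y\times\B\simeq\B$.
\end{proposition}

\proof
Fix $J\subset I$ and condition the process on two typical values $x_J$ and $x'_J$. Among the couplings of the two conditional laws, take one that minimizes a convergent sum, with positive weights, of the disagreement probabilities $p_i$. Resampling a coordinate $i\notin J$ by an optimal coupling of the two laws $\pi_i$ changes no other $p_j$. Hence $p_i\le\sum_jc_{ij}p_j$, and iteration gives
\begin{equation}\label{comparison}
p_i\le\sum_{j\in J}d_{ij}\one[x_j\ne x'_j]\qquad(i\notin J),
\end{equation}
where the matrix $d=\sum_{n\ge1}c^n$ has row sums at most $1$.

Give each $i$ an independent uniform time $t_i$. Put $J_i=\{j:t_j<t_i\}$, and let $\rho_i$ be the law of $x_i$ given $t$ and $x_{J_i}$. Given $(x,t)$, choose independently for each $i$ a family $E_i=(E_i(y))_y$ of independent standard exponential variables, conditioned on $E_i(y)/\rho_i(y)$ being smallest at $y=x_i$. By Lemma~\ref{relative}, the action on $(x,t,E)$ is isomorphic to $Y\times\B$.

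Given $t$, the family $E_i$ has the unconditioned exponential law and is independent of $(x_j,E_j)_{j\in J_i}$. Applying this to finitely many indices in the order of their times, we see that the pairs $(t_i,E_i)$ are i.i.d. We also see that the law of $x_{J_i}$ given $(t,E)$ depends only on $t$ and $E_{J_i}$. It remains to show that $(t,E)$ determines $x$.

Let $x,x'$ be conditionally independent copies given $(t,E)$. Given $t$, the pair $(x_{J_i},x'_{J_i})$ is independent of $E_i$. For fixed $\rho_i,\rho'_i$, the minimizers of $E_i/\rho_i$ and $E_i/\rho'_i$ agree with probability at least
\[
\frac{\sum_y\min(\rho_i(y),\rho'_i(y))}{\sum_y\max(\rho_i(y),\rho'_i(y))}\ge1-2\TV(\rho_i,\rho'_i).
\]
By (\ref{comparison}), the probabilities $u_i$ that $x_i\ne x'_i$ given $t$ therefore satisfy $u_i\le2\sum_{j\in J_i}d_{ij}u_j$. Iterate $n$ times and average over $t$. A given chain of $n+1$ indices has decreasing times with probability at most $1/(n+1)!$, so the mean of $u_i$ is at most $2^n/(n+1)!$. Thus $x=x'$.
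\qed

\sep

We now fix $\Lambda$ and construct the forest. For a finite symmetric set $S\subset\Lambda$, let $\|S\|$ be the norm on $\ell^2(\Lambda)$ of averaging over $S$. Suppose that $g$ is a product, in any order, of fixed elements and of $n\ge1$ independent uniform elements of $S$. By the Cauchy--Schwarz inequality, for finite $E\subset\Lambda$,
\begin{equation}\label{spread}
\Pr(g\in E)\le\|S\|^{n-1}\bigl(|E|/|S|\bigr)^{1/2}\le\|S\|^n|E|^{1/2}.
\end{equation}

\begin{lemma}[cf.\ \cite{Th15}]\label{sets}
There is $k_0\ge1$ such that, for all small $\rho>0$, some finite symmetric set $S$ satisfies $\|S\|\le\rho$ and $|S|\le\rho^{-k_0}$.
\end{lemma}

\proof
By Kesten's criterion, some finite symmetric $\Sigma$ has $\|\Sigma\|<1$. Let $\nu$ be the $n$th convolution power of the uniform measure on $\Sigma$. It has at most $m=1+n\log_2|\Sigma|$ dyadic level sets, and one of them, $S$, has mass at least $1/m$. The uniform measure on $S$ is at most $2m\nu$. Hence $\|S\|\le2m\|\Sigma\|^n$ and $|S|\le|\Sigma|^n$, and we may take $n=O(\log(1/\rho))$.
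\qed

Put $\alpha=1/(8k_0)$. We use a small $\eps>0$ and
\[
q=\eps^{b_1},\qquad\tau=\eps^{b_2},\qquad\sigma=\eps^{b_3}.
\]
Here $b_1$, $b_2/b_1$ and $b_3/b_2$ are chosen sufficiently large, in this order, in terms of $k_0$ alone; in particular $b_2\ge18b_1$. \emph{The letter $M$ denotes $\eps^{-C}$, where $C$ is an absolute constant that may change from line to line.} Let $S$ and $T$ be given by Lemma~\ref{sets} for $\rho=\sigma$ and $\rho=\tau$. Let $D\ni1$ be a symmetric set with $100/\eps\le|D|\le100/\eps+2$, and order it.

We call the elements of $\Lambda$ \dfn{sites}. There are two kinds of \dfn{objects}. A \dfn{center} is a site. A \dfn{wire} is a triple $(x,s,t)\in\Lambda\times S\times T$; it has \dfn{labels} $s,t$ and two \dfn{tips}, and is oriented from the tip at $x$ to the tip at $xst$. An object \dfn{meets} a set of sites if it is a center in that set or has a tip there.

The random configuration $\omega$ contains independent Poisson numbers of copies of all objects, with mean $\eps/20$ for a center and $\lambda=\eps/(2|S||T|)$ for a wire. A site thus carries $\eps$ tips on average. The resulting $\Lambda$-action $\Omega$ is a Bernoulli shift. Since $\log(|S||T|)=O(\log(1/\eps))$, its base has entropy $O(\eps\log(1/\eps))$.

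A tip that is alone at its site $x$ is assigned to the first center of $\omega$ in $xD$, if there is one. The tips assigned to $c$ lie in $cD$. List them in the order of $D$ and cut the list into consecutive triples, the last of which may be incomplete. These sets, and the unassigned tips taken singly, are the \dfn{bundles}. The bundle of a tip at $x$ is determined by the objects that meet its \dfn{window} $xD^3$. The wires join the bundles into a graph, whose components we call \dfn{clusters}.

For now we also allow ourselves independent \dfn{extra variables}. Each tip $h$ gets a uniform \dfn{priority}, and a fresh copy $\omega'_h$ of $\omega$ on the objects that meet its window. Each wire gets a \dfn{coin} that succeeds with probability $q$. We write $\PP$ for the measure on configurations with a \dfn{root} tip at the identity, obtained by summing over the tips there.

Define positive operators on $\ell^2(\Lambda)$ by
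\[
\Pi f(x)=\frac1{|S||T|}\sum_{s,t}f(xst),\qquad Jf(x)=\sum_{g\in D^2}f(xg),\qquad\KK=(\Pi+\Pi^*)J.
\]
Then $\|\KK\|\le\theta:=2|D^2|\tau\le M\tau$. The operator $\KK$ dominates one step along a wire followed by a step within a bundle. By the Mecke formula, the expected number of cycles of $n$ wires through the root is at most $\theta^n$. So each wire lies on finitely many cycles, and all blocks (maximal $2$-connected subgraphs) are finite.

In every cycle, detach the tip of highest priority from its bundle. This is the minimal spanning tree rule in each block, so it turns each cluster into a tree with the same wires. The \dfn{vertices} of this tree are the detached tips and what remains of the bundles. We order the tips of a vertex cyclically by priority. A \dfn{branch vertex} is one whose removal leaves three infinite components.

\begin{lemma}\label{branch}
Branch vertices exist. In a tree that has one, the branch vertices are the vertices of a $3$-regular tree, whose edges are the finite components left by their removal.
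\end{lemma}

\proof
The proportion of tips that are not alone is at most $\eps+\tau$, and the proportion that find no center is at most $e^{-5}$. There are at most two tips per center in incomplete triples, a proportion of at most $1/10$. The proportion whose bundle lies on a cycle is at most $M\tau$. Thus more than $3/4$ of the tips lie in vertices with three tips. The density of vertices is then less than $\eps/2$, which is the density of wires, so the mean degree exceeds $2$. This is impossible if every tree is finite or has at most two ends \cite[Th.~6.2]{AL07}.

A component left by removing the branch vertices is adjacent to at most two of them. If it were infinite, it could send infinite mass to one of them, contrary to the mass-transport principle. So it is finite, and it is adjacent to exactly two.
\qed

The \dfn{core} of a cluster is the set of sites of its tips that lie in bundles with more than one tip. Give each site of the core a \dfn{spare} uniform variable. Let $U$ be the space of configurations $\omega$, with extra and spare variables on the cluster of the root only, in which the root belongs to a branch vertex. Its measure is $\PP$, normalized.

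We can move the root to the next tip of its vertex, or across the adjacent edge of the $3$-regular tree. These moves define a free action of $\Z/3*\Z/2$ on $U$, which preserves the measure by mass transport. We identify $\F$ with the commutator subgroup of this group, which is free of rank $2$ and has index $6$. Our main task is to prove:

\begin{proposition}\label{key}
The action of\/ $\F$ on $U$ is isomorphic to $\B$.
\end{proposition}

\sep

We need to record where a tree interacts with itself. Let $V$ be a set of wires of $\omega$. An object is \dfn{owned} by the tip of highest priority among the tips of $V$ whose windows it meets. For a tip $h$ of $V$, the \dfn{environment} $\omega^V_h$ is a configuration on the objects that meet the window of $h$. It agrees with $\omega-V$ on the objects owned by $h$, and with $\omega'_h$ on the others.

For finite $V$, the Mecke formula turns the $\omega_h^V$ into independent Poisson configurations, independent of the priorities. One recovers $\omega-V$ on the windows by \dfn{merging} them, that is, by reading each object from its owner. We write $\omega_h$ when $V$ is the cluster of $h$, and we always record $\omega_h$ relative to the site of $h$.

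The \dfn{footprint} of $h$ consists of its window and the sites of the tips of the wires in $\omega_h$. Two tips are in \dfn{contact} if the footprint of one meets the window of the other.

Suppose that a wire $e$ with labels $s,t$ has a tip at the site $y$, in the vertex $v$. Whatever $t$ is, the windows of the other endpoint of $e$ lie in $y(sT)^{\pm1}D^5$, where the sign is given by the orientation. We say that $e$ is \dfn{shadowed} at $v$ if, for some tip $h$ of $v$, a wire in $\omega_h$ joins the window of $h$ to this set.

A path of $n\ge1$ wires is \dfn{bad} if its two extreme vertices contain tips in contact, or if it is a single shadowed wire. A wire is \dfn{active} if it lies on a bad path. It is \dfn{flagged} if it is active or its coin succeeds. The purpose of the coins is that a flag should say very little about activity.

A \dfn{frame} is a finite tree of oriented, unlabelled wires in which each vertex has a prescribed shape. A shape is a cyclically ordered set of one, two or three distinct sites in a translate of $D$, taken up to translation; these are the positions of the tips. Tips whose wires do not belong to the frame are \dfn{loose}. We write $|G|$ for the number of vertices of a frame $G$. There are at most $M^n$ rooted frames with $n$ vertices.

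A \dfn{marked tree} is a frame together with a set of flagged wires and the $S$-labels of the unflagged wires. These data are its \dfn{marks}. Its \dfn{hidden variables} are the remaining labels and the priorities and environments of all tips. Under the measure $P$, with expectation $E$, the hidden variables are independent, the labels and priorities being uniform and the environments Poisson. They determine the positions of all tips up to translation, so the notions above make sense for marked trees.

For a marked tree $G$, consider the configuration formed by its tips and its merged environment. Put $w_G=1$ if the bundles of the tips of $G$ contain no other tips and the detaching rule yields exactly the vertices of $G$, with their cyclic orders. Otherwise put $w_G=0$. Let $\act$ be the number of active wires, and define
\[
W_G=w_G\,q^{-\act}\,\one[\text{all active wires are flagged}],\qquad Z(G)=E\,W_G .
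\]
Given the labels and environments, the coins produce a prescribed set of $f$ flags among $n$ wires with probability $q^{f-\act}(1-q)^{n-f}$ if this set contains all active wires, and with probability $0$ otherwise. This explains the definition of $W_G$. Removing a wire $e$ from $G$ leaves two marked trees $G'$ and $G''$, in which the tips of $e$ become loose. We note four facts.

\smallskip
(a) \emph{If $e$ is not active, then $W_G=W_{G'}W_{G''}$.} Indeed, the windows on the two sides are disjoint, and an object that meets windows on both sides is absent from every environment. Merging, bundling and detaching therefore take place on each side separately.

(b) \emph{If $G$ is a single vertex, then $Z(G)\ge1/M$.} Indeed, let its sites $x$ lie in $cD$. It suffices that the priorities be in the right cyclic order and that the merged environment have a center at $c$, no other center in the sets $xD$, and no tip in $cD$.

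(c) \emph{If $w_G=1$, then $G$ is \dfn{spaced}}: a tip in a vertex with more than one tip shares its site with no other tip of $G$.

(d) \emph{For any marks, a path of $n$ wires is bad with $P$-probability at most $M\tau^n$.} Indeed, suppose that the environments of its extreme vertices contain $N$ wires, so that $E\,N\le M$. A contact confines the product of the labels and displacements along the path to a set of size at most $M(1+N)$, and we apply (\ref{spread}) to the $T$-labels. At most $2|T|$ wire objects join two given sites. Hence, given the labels, a wire is shadowed at a given vertex with probability at most $M|T|/|S|\le\tau^2$.
\smallskip

\begin{lemma}\label{moment}
If $G$ has $n$ wires, all flagged, then $E\bigl[\one[G\text{ spaced}]\,q^{-3\act}\bigr]\le M^n$. This remains true if the intensities of the environments are doubled.
\end{lemma}

\proof
Assume $n\ge1$, and let $a_1$ be the number of shadowed wires. Given the labels, shadowing occurs independently at different vertices. Hence $E\,q^{-9a_1}\le(1+3\tau^2q^{-27})^{n+1}\le2^{n+1}$.

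Root $G$ at a vertex and order the vertices depth-first, either from left to right or from right to left. Call a wire \emph{early} if a tip below it is in contact with a tip of a vertex that precedes all the vertices below it. Every active wire is shadowed, or is early for one of the two orders. By H\"older's inequality, it suffices to fix an order and show that $E[\one[G\text{ spaced}]\,q^{-9a_2}]\le M^n$, where $a_2$ counts the early wires.

Go through the wires in this order and partition them into downward paths. If a wire is still unused and is early, take the path that starts with it and descends to a vertex witnessing this; call that path a \emph{hit}. If it is unused and not early, let it form a path by itself. The hits have total length at least $a_2$, and there are at most $3^n$ possible outcomes. Fix an outcome whose hits have lengths $\ell_j$, with sum $\ell$. Since $q^{-9}\tau^{1/2}\le1$, it suffices to show that $G$ is spaced and has this outcome with probability at most $M^n\tau^{\ell/2}$.

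Reveal the environments at the root, and then the labels and environments of the paths, one path at a time. For the outcome to occur, a footprint of the last vertex of the $j$th hit must meet a footprint revealed before that hit. Let $F_j$ be this event, and let $p_j$ be its conditional probability given what was revealed before. Then $E\prod_j(\one_{F_j}/p_j)\le1$.

Let $x_j$ be the site from which the $j$th hit departs, and let $H$ be the union of all footprints of $G$. Since all labels are hidden,
\[
p_j\le(\KK^{\ell_j}L\one_H)(x_j),\qquad\text{where}\quad
Lf(x)=\sum_{g\in D^3}\bigl(f+\eps\Pi f+\eps\Pi^*f\bigr)(xg).
\]
If $G$ is spaced, the $x_j$ are distinct. Grouping the hits by length and using the Cauchy--Schwarz inequality, we get
\[
\sum_j(2\theta)^{-\ell_j}p_j\le\sum_{m\ge1}2^{-m}\|L\|\sqrt{n|H|}\le M(n+|H|).
\]
The inequality $u\le Re^{u/R}$, with $R=M|D|^3$, now gives
\[
\prod_jp_j\le(2\theta)^\ell M^n\exp\bigl((n+|H|)/|D|^3\bigr).
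\]
We have $|H|\le3(n+1)|D|^3+N$, where $N$ is Poisson with mean at most $6(n+1)|D|^3$. So $E[\one[G\text{ spaced}]\prod_jp_j]\le M^n\tau^\ell$. Finally, write $\prod_j\one_{F_j}=(\prod_j\one_{F_j}/p_j)^{1/2}(\prod_jp_j)^{1/2}$ and apply the Cauchy--Schwarz inequality once more.
\qed

Write $P_G$ for the probability measure $W_GP/Z(G)$. The next lemma shows in particular that $Z(G)>0$.

\begin{lemma}\label{cut}
Let $G$ be any marked tree.\\
{\rm(i)} For each wire $e$, we have $\bigl|Z(G)/(Z(G')Z(G''))-1\bigr|\le\eps$.\\
{\rm(ii)} For each subtree $A$, the law under $P_G$ of the hidden variables of $A$ has a density of norm at most $M^{|A|}$ in $L^2(P)$.
\end{lemma}

\proof
We prove (ii) and the lower bound in (i) together, by induction on the number of wires. Sample $G'$ and $G''$ independently from $P_{G'}$ and $P_{G''}$, and the hidden labels of $e$ uniformly. By (d), the inductive hypothesis (ii) and the Cauchy--Schwarz inequality, a path of $n$ wires through $e$ is bad with probability at most $M^n\tau^{n/2}$. Summing over paths, we find that $e$ is active with probability at most $\eps/2$. The lower bound follows from (a).

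To prove (ii) for $G$, let $B$ consist of $A$ and all active wires joined to $A$ by active wires. Let $\mathcal E_B$ be the event that each wire of $B$ outside $A$ is active within $B$. The wires leaving $B$ are not active, so (a) gives
\[
W_G\le\sum_{B\supset A}W_B\one_{\mathcal E_B}\prod_QW_Q,
\]
where $Q$ runs over the components of the complement of $B$. Put $k=|B|-|A|$. Repeated use of the lower bound, together with (b), gives $Z(G)\ge M^{-|B|}\prod_QZ(Q)$.

Where $W_B\ne0$, every bad path of $B$ lies in a component of the flagged wires. These components have independent hidden variables. Using (c) and applying Lemma~\ref{moment} to each component, we obtain
\[
E\bigl[W_B^2\one_{\mathcal E_B}\bigr]\le M^{|B|}q^k .
\]
For each $k$, the number of choices of $B$ is at most exponential in $|A|+k$. The norm of the density is therefore at most $\sum_kM^{|A|+k}q^{k/2}\le M^{|A|}$. This last constant does not depend on the one in the inductive hypothesis, so the induction closes.

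The first computation now shows that $P_G(e\text{ is active})\le\eps/2$. By (a), $Z(G)\le Z(G')Z(G'')+\eps Z(G)/2$, which gives the upper bound.
\qed

We shall twice use the following observation.

\smallskip
(e) \emph{If a path of $r$ wires in a tree is covered by a family of paths, then some vertex-disjoint members of the family have total length $\ell\ge r/2$ and form, with the given path, a subtree with at most $3\ell$ wires.} Indeed, take a minimal subcover and order its intersections with the given path. Then keep either the even-numbered or the odd-numbered members.
\smallskip

\begin{lemma}\label{cross}
Consider a marked path $e_1,\dots,e_r$ of $r\ge1$ wires, with marked trees hanging from its interior vertices. For $i,j\in\{1,2\}$, form $G_{ij}$ by attaching a marked tree $A_i$ at the outer tip of $e_1$ and a marked tree $B_j$ at the outer tip of $e_r$. Then
\[
\Bigl|\log\frac{Z(G_{11})Z(G_{22})}{Z(G_{12})Z(G_{21})}\Bigr|\le2\eps^r .
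\]
\end{lemma}

\proof
Take independent samples from $P_{G_{11}}$ and $P_{G_{22}}$. A \emph{hybrid} is obtained by choosing one of the $A_i$ and one of the $B_j$, with their sampled values, and taking each hidden variable of the common part from either sample. Call $e_m$ \emph{blocked} if it is active in some hybrid.

Suppose that all $r$ wires are blocked, and apply (e). We get vertex-disjoint paths of total length $\ell\ge r/2$, each bad in some hybrid. They lie in a single $G_{ij}$, since at most one of them reaches each of the two attached trees. The number of such systems of paths is at most exponential in $\ell$. By (d), a given system has this property with probability at most $(M\tau)^\ell$ under $P\otimes P$. It involves a subtree with $O(\ell)$ vertices in each sample. By Lemma~\ref{cut}(ii), all $r$ wires are therefore blocked with probability at most $\sum_{\ell\ge r/2}M^\ell\tau^{\ell/2}\le\eps^r$. The same bound holds for samples of $G_{12}$ and $G_{21}$.

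If some wire is not blocked, exchange between the two samples everything beyond the first such wire. This does not change the set of hybrids, so the operation is invertible. It preserves the product measure $P\otimes P$ and, by (a), the product of the two weights $W$. Thus $Z(G_{11})Z(G_{22})$ and $Z(G_{12})Z(G_{21})$ become equal when each is multiplied by a number in $[1-\eps^r,1]$.
\qed

\sep

We return to the tree of the root and compare it with these finite models. In the next two statements, $P$ refers to a frame all of whose labels are hidden.

Let $A$ be a rooted frame. Let $\mathcal E$ be an event that depends on its labels and environments and is increasing in the environments. Then
\begin{equation}\label{dominate}
\PP(\text{the tree contains $A$ at the root, and $\mathcal E$ holds})\le P^+(\mathcal E,\ A\text{ spaced}),
\end{equation}
where $P^+$ is $P$ with the intensities of the environments doubled. To see this, apply the Mecke formula to the set $V$ of wires that have a tip in $A$. Each contributes a total intensity of at most $\eps\le1$. Moreover, $\omega_h$ is at most $\omega^V_h$ plus the part of $\omega'_h$ not used in $\omega_h^V$.

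There is also an exact formula. Add a single loose tip at the identity to $\omega$, and let $\beta$ be the law of its cluster, with its priorities, environments and coins. Let $G$ be a rooted frame with $n$ wires and $k$ loose tips. We can glue $k$ such clusters to these tips by new wires $e_1,\dots,e_k$. Call the result \dfn{separated} if no two tips in different ones of the $k+1$ parts are in contact.

\begin{lemma}\label{glue}
Fix the orientations of $e_1,\dots,e_k$. On the event that the tree contains $G$ at the root and is separated there, the measure $\PP$ is the restriction to separated outcomes of
\[
(\eps/2)^{n+k}\;(w_GP)\otimes(\text{uniform labels on }e_1,\dots,e_k)\otimes\beta^{\otimes k},
\]
with independent coins on the wires of $G$ and on the $e_j$.
\end{lemma}

\proof
Explore the cluster beyond each $e_j$ for $R$ generations, at each step finding the bundles of the newest tips and adding the wires of these bundles. Let $V$ consist of the wires found, the $e_j$ and the wires of $G$. Replace each $\omega_h$ by $\omega_h^V$. For the product measure, truncate each of the $k$ clusters in the same way.

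By the Mecke formula, the measure of a truncated outcome is $\lambda^{|V|}$ times the law of independent priorities and environments, restricted to the event that the merged environment and the tips of $V$ produce the prescribed bundles. For a separated outcome this event splits into the corresponding events for the $k+1$ parts, as in (a). So the two measures agree on separated truncated outcomes.

As $R\to\infty$, each $\omega_h^V$ is eventually equal to $\omega_h$. Hence the truncations of an outcome that is not separated are eventually not separated. Conversely, consider a separated outcome and a wire in $\omega_h^V$. There are three possibilities. It comes from $\omega'_h$, and then it is also in $\omega_h$. Or it belongs to the cluster, and then both of its tips lie in one part. Or it lies outside the cluster, and then it is in $\omega_{h'}$ for its owner $h'$. In no case can it meet windows of two different parts. So all truncations are separated, and we may let $R\to\infty$.
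\qed

On $U$, call the vertices and edges of the $3$-regular tree of Lemma~\ref{branch} \dfn{pieces}. They are indexed by a set $I$ on which $\F$ acts freely with five orbits. Let $x_i$ be the marks of the piece $i$, read from a reference tip chosen $\F$-equivariantly. For a vertex, $x_i$ is its shape. For an edge, $x_i$ is the marked finite tree between two branch vertices, including the wires that lead to them. Let $Y_0$ be the factor of $U$ given by $(x_i)$, and $Y$ the factor given by the marks and the hidden variables together.

Call a path of $n$ wires \dfn{suspect} if one of the following holds:
\begin{itemize}
\item more than $\alpha n$ of its wires are flagged;
\item for some values of the hidden labels, windows of its two extreme vertices intersect;
\item $n\ge2$ and, for some values of the hidden labels, some object meets a window of each extreme vertex.
\end{itemize}
This depends only on the marks. A wire on no suspect path is \dfn{free}, and the components left by removing the free wires are \dfn{islands}. A free wire is unflagged. Whatever the hidden variables are, \emph{a free wire is active only if it is shadowed, and if it is not shadowed there is no contact across it.}

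\begin{lemma}\label{islands}
Almost surely on $U$, all islands are finite. Moreover, if the marks of one piece are replaced by any other value, then only finitely many suspect paths meet the new piece.
\end{lemma}

\proof
We first show that, for a rooted frame $A$,
\begin{equation}\label{flags}
\PP(\text{the tree contains $A$ at the root, with at least $j$ flags})\le M^{|A|}q^{j/2}.
\end{equation}
If at least $j/2$ coins succeed, the bound is clear. Otherwise at least $j/2$ wires of $A$ are active. Add to $A$ one bad path through each of them. This gives a frame $B$ with, say, $k$ more wires, at least $j/2+k$ of whose wires are active within $B$. There are at most $M^{|A|+k}$ choices of $B$. By (\ref{dominate}) and Lemma~\ref{moment}, each has measure at most $M^{|A|+k}q^{3(j/2+k)}$. Summing over $k$ gives (\ref{flags}).

Next fix the frame of a path of $n$ wires. Say that it has a \emph{coincidence} if it satisfies the second or third condition above for some set of at most $\alpha n$ flags. This depends only on the $S$-labels. There are at most $2^n$ sets of flags and, for each, at most $|T|^n|S|^{\alpha n}$ values of the hidden labels. For each value, the product along the path is confined to a set of size at most $M|S||T|$, or at most $M$ if $n=1$. By (\ref{spread}), the remaining $S$-labels achieve this with probability at most $M|T|\sigma^{n/4}$. Since $|S|^\alpha\le\sigma^{-1/8}$, a coincidence has probability at most
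\begin{equation}\label{coincidence}
\bigl(M|T|^2\sigma^{1/8}\bigr)^n\le q^n .
\end{equation}

If the island of the root is infinite, then for every $r$ some path of $r$ wires from the root vertex is covered by suspect paths. Apply (e). Either the resulting subtree contains at least $\alpha\ell/2$ flags, or disjoint paths of total length at least $\ell/2$ have coincidences. By (\ref{dominate}), (\ref{flags}) and (\ref{coincidence}), this has measure at most
\[
\sum_{\ell\ge r/2}M^\ell\bigl(q^{\alpha\ell/4}+q^{\ell/2}\bigr),
\]
which tends to $0$. By mass transport, all islands are finite.

Finally, fix the old and new values of a piece at the root. A path of $n$ wires that meets the new piece consists of a bounded part inside it and at most two paths of the old tree. If it is suspect and $n$ is large, then either these two paths carry at least $\alpha n/2$ flags, or their $S$-labels lie in a set whose probability is $O(q^n)$, by the proof of (\ref{coincidence}). The expected number of such paths is $O(M^nq^{\alpha n/4})$, which is summable.
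\qed

\noindent{\it Proof of Proposition~\ref{key}.}\enspace
We show that
\[
U\simeq Y\times\B\simeq Y_0\times\B\simeq\B .
\]

A point of $Y$ determines the cluster of the root and, by merging, all of $\omega$ on the objects that meet its windows. The cluster can be explored by examining only those objects, so the other coordinates of $\omega$ are conditionally independent given $Y$. So are the unused coordinates of the $\omega'_h$, the coins of the active wires and the spare variables. Together with $Y$, these determine the point of $U$. Each of them sits at a site $y$. Attach it to the first tip of a branch vertex in a fixed enumeration $yg_1,yg_2,\dots$ of $\Lambda$, and thereby to an element of $\F$. The spare variables make the conditional laws atomless, so Lemma~\ref{relative} gives $U\simeq Y\times\B$.

Now let $G$ be a finite subtree that contains the root and whose outgoing wires $e_1,\dots,e_k$ are free. Given such marks, the requirement that the $e_j$ be inactive says only that they are not shadowed. This is a separate condition on each of the $k+1$ parts. By Lemma~\ref{glue}, given all the marks and the hidden variables outside $G$, those of $G$ have law proportional to
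\begin{equation}\label{local}
W_G\,\one[\text{no $e_j$ is shadowed at a vertex of }G]\;P .
\end{equation}
By (a), this density is a product over the islands in $G$, and it does not involve the $T$-labels of free wires. Those labels are uniform. By Lemma~\ref{islands}, such trees $G$ exhaust the whole tree. So $Y$ arises from $Y_0$ by independent sampling on finite sets, and Lemma~\ref{relative} gives $Y\times\B\simeq Y_0\times\B$.

It remains to check the hypothesis of Proposition~\ref{dobrushin} for $Y_0$. For a value $y$ of a piece, let $p(y)$ be the product, over its wires, of $\eps q/2$ for a flagged wire and $\eps(1-q)/(2|S|)$ for an unflagged one. Place the root at the reference tip of the piece $i$, and fix two values $y,y'$ of $x_i$. By Lemma~\ref{islands}, we can choose $G$ as above so that it contains the piece and its outgoing wires are free for both values. By Lemma~\ref{glue}, the conditional probabilities of $y$ and $y'$ are proportional to $p(y)$ and $p(y')$ times the respective total masses of (\ref{local}). If we enlarge $G$ beyond the $e_j$, then by (a) the two values of $Z$ are these masses times a common factor. Therefore
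\begin{equation}\label{ratio}
\frac{\pi_i(x)(y)}{\pi_i(x)(y')}=\frac{p(y)\,Z(G^y)}{p(y')\,Z(G^{y'})},
\end{equation}
where $G^y$ is any sufficiently large finite union of pieces, forming a marked tree, with $x_i$ set to $y$.

Let $d(i,j)$ be the distance in the tree whose nodes are the pieces. Change $x_j$ in these finite trees. If $r\ge1$ wires lie on the path strictly between the pieces $i$ and $j$, then Lemma~\ref{cross} shows that the logarithm of the right side of (\ref{ratio}) changes by at most $2\eps^r$. If there is no such wire, then $d(i,j)\le2$. In that case we cut the wire of $i$ or $j$ that leads to the branch vertex at which they meet, and Lemma~\ref{cut}(i) bounds the change by $5\eps$. Since $r\ge(d(i,j)-2)/2$, the change is always at most $c_{ij}:=5\eps^{d(i,j)/4}$.

Given $x$ and $x'$, take the finite trees large enough for both, and change one piece at a time. We find that $\log\bigl(\pi_i(x)(y)/\pi_i(x')(y)\bigr)$ oscillates in $y$ by at most $\sum_{j\ne i}c_{ij}\one[x_j\ne x'_j]$. This sum therefore bounds the total variation distance. At most $3\cdot2^d$ pieces lie at distance $d$ from $i$, so $\sum_{j\ne i}c_{ij}\le1/2$ for small $\eps$.
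\qed

\sep

Two steps remain. We must find the extra variables inside $K^\Lambda$, and pass from a subset to the whole space.

\begin{lemma}\label{allocate}
There is a $\Lambda$-equivariant measurable rule on $\Omega$ that assigns to each infinite cluster a partition of $\Lambda$ into infinite sets indexed by the core of the cluster.
\end{lemma}

\proof
By the Mecke formula, the probability that two sites lie in the same core is at most the corresponding entry of the bounded operator $M\sum_{n\ge0}J\KK^n$. So, for finite $A\subset\Lambda$, the expected number of pairs in $A^2$ that lie in the same core is at most $M|A|$.

Treat each infinite cluster separately, in rounds $n=1,2,\dots$. In each round, for $j=1,2,\dots$, every site $x$ of the core that has not yet been served in that round takes $xg_j$ if this site is still available. If some $x$ is not served in round $n$, then all of $\Lambda$ has been distributed, with at most $n$ sites going to each site of the core. Call such a cluster \emph{$n$-full}.

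By mass transport, the expected number of $n$-full clusters is at most $n$. By ergodicity, their number is a constant $k$. If $k\ge1$, the union of their cores has a positive density $\delta$. The expected number of pairs above is then at least $\delta^2|A|^2/k$, which is false for large $A$. So every site of the core is served in every round. At the end, give each remaining site $y$ to the first $yg_j$ in the core.
\qed

\begin{lemma}\label{rescale}
Let $\Lambda$ act ergodically on $X$. Suppose that some subset $U$ of positive measure carries an action of\/ $\F$ that is isomorphic to $\B$ and whose orbits lie in $\Lambda$-orbits. Then $X$ carries such an action as well.
\end{lemma}

\proof
Write $\F=\langle a,b\rangle$ and identify $U$ with $[0,1]^{\F}$. For $0<t\le1$, let $U'$ be the set where the coordinate at the identity is at most $t$. The first-return maps of $a$ and $b$ to $U'$ generate a free action of $\F$. In the old Cayley tree, the edges of a new orbit are segments with disjoint interiors. Exploring outward shows that their lengths are i.i.d.\ geometric. Given these lengths, all the old coordinates are independent and atomless. Attach each coordinate to the initial point of a nearest segment, breaking ties equivariantly. By Lemma~\ref{relative}, the action on $U'$ is isomorphic to $\B$.

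Choose $t$ so that $U'$ has measure $1/n$ in $X$ for an integer $n$. By ergodicity, we may identify $X$ with $U'\times\Z/n$ so that $(z,i)$ lies in the $\Lambda$-orbit of $z$. Choose elements $a_j,b_j$ $(j\in\Z/n)$ that freely generate a subgroup of the new copy of $\F$. This subgroup acts on $U'$ as a Bernoulli shift, whose base we identify with $(\Z/n)^4\times[0,1]$. Let $u_1,\dots,u_4$ be the first four coordinates at the identity. Define a bijection of $X$ by
\[
a(z,i)=\bigl(a_jz,\;j-u_2(a_jz)\bigr),\qquad\text{where }j=i+u_1(z),
\]
and define $b$ in the same way from $b_j,u_3,u_4$.

A reduced word in $a,b$ acts on $z$ through a reduced word of the same length in the $a_j,b_j$. So the action is free, and distinct points of an orbit have distinct first coordinates. At each point, record $i$ and the indices $j$ of its two outgoing edges. When we explore an orbit outward, each new point brings four fresh uniform variables $u_1,\dots,u_4$. These are in bijection with its index $i$ and the indices of its three new edges. Hence the records are i.i.d. They determine the variables $u_1,\dots,u_4$ along the orbit, and the other coordinates remain independent. Lemma~\ref{relative} again gives an isomorphism with $\B$.
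\qed

\sep

\noindent{\it Proof of Theorem~\ref{main}.}\enspace
Take $\eps$ so small that the base of $\Omega$ has less entropy than $(K,\kappa)$. By Seward's theorem, $K^\Lambda\simeq\Omega\times K_1^\Lambda$ for some non-trivial base $K_1$. For each infinite cluster, Lemma~\ref{allocate} regroups the $K_1$-coordinates into infinite i.i.d.\ sequences indexed by the core. Each sequence is equivalent to one uniform variable, so this is an equivariant and invertible recoding of $K_1^\Lambda$ as independent uniform variables on the core.

Every wire of an infinite cluster has a tip in the core. We can therefore split these uniform variables into the extra and spare variables of the cluster. A tip of a branch vertex is alone at its site, so $U$ becomes a subset of $K^\Lambda$, of positive measure by Lemma~\ref{branch}. Moving the root is a translation by an element of $\Lambda$. The theorem now follows from Proposition~\ref{key} and Lemma~\ref{rescale}.
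\qed

\sep

\noindent{\it Proof of Corollary~\ref{optimal}.}\enspace
Realization is transitive, so Theorem~\ref{main} gives one implication. For the other, take $\Lambda=\F$. The restriction of $\B$ to a subgroup $\mathbf F_r$ is a Bernoulli shift, and all non-trivial Bernoulli shifts of $\mathbf F_r$ are orbit equivalent by \cite{Bo11a}.
\qed

\sep

\noindent{\it Proof of Proposition~\ref{obstruction}.}\enspace
Every finite-valued function $\phi$ on $\B$ satisfies the entropy inequality
\[
H(\phi)\le H(\phi\circ a\mid\phi)+H(\phi\circ b\mid\phi);
\]
see \cite[Cor.~1.8]{Bo10} and \cite[Th.~2.3]{GH19}. Suppose that $\B$ is realized in an action of $\Lambda$. Choose a finite $\Sigma\subset\Lambda$ such that $ax,bx\in\Sigma x$ outside a set of measure $1/4$. If $\phi$ is a factor map onto a transitive $\Lambda$-set with $m$ points, the inequality gives
\[
\log m\le2\log(|\Sigma|+1)+\tfrac12\log m ,
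\]
which bounds $m$. The example has the factors $\mathrm{SL}_3(\Z/p^n)$. It is ergodic because the Bernoulli factor is mixing, and it has spectral gap by property~(T).
\qed

\sep

\noindent{\it Proof of Corollary~\ref{wreath}.}\enspace
We have $L(H\wr\Lambda)=L^\infty(\hat H^\Lambda)\rtimes\Lambda$, where $\hat H$ carries its Haar measure. By Theorem~\ref{main}, $L^\infty(\hat H^\Lambda)$ and the unitaries of the $\F$-action generate a copy of $L^\infty([0,1]^{\F})\rtimes\F=L(\Z\wr\F)$. An element that commutes with this copy lies in the Cartan subalgebra and is $\F$-invariant, so it is a scalar.
\qed

\sep

We do not obtain a bound on how far the generators of $\F$ move points, so Theorem~\ref{main} does not contain Kun's theorem. The proof also uses the independence of the coordinates throughout, and Proposition~\ref{obstruction} shows that positive entropy and spectral gap are no substitute for it.

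\medskip\noindent
\textbf{Question:} Can the action in Theorem~\ref{main} be chosen so that its two generators use only finitely many elements of $\Lambda$? Is $\B$ realized in every free factor of a Bernoulli shift of a non-amenable group?

\end{document}
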